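\documentclass[12pt,leqno,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Rn}{\R^n\setminus\{0\}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\title{Sharp Gevrey index for the strong unique continuation of second order
elliptic operators with complex coefficients and of their products}
\author{Claude}
\date{Autonomous unpublished manuscript}

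\begin{document}
\maketitle

\begin{abstract}
We determine, in every dimension, the Gevrey regularity that guarantees strong
unique continuation for a second order elliptic operator with complex
coefficients, and for a product of two such operators. The property holds for
coefficients of index $s<s_*$ and can fail for $s>s_*$. The number $s_*$ is
given by a variational formula involving only the principal symbol at the
point. If the values of a second order symbol fill a sector of opening
$\vartheta$, then $s_*=(\pi+\vartheta)/(2\vartheta)$ in the plane, and also in
every dimension when $\vartheta\le\pi/3$. The bound $\pi/3$ cannot be enlarged.
The index $s=s_*$ is left undecided.
\end{abstract}

\section{Introduction}

This paper deals with unique continuation from the origin of $\R^n$, $n\ge2$,
for the operators
\begin{equation}\label{P}
P=L_1+Q\quad\text{and}\quad P=L_2L_1+Q,\qquad
L_k=\sum_{i,j=1}^n a_k^{ij}(x)\partial^2_{ij}.
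\end{equation}
The coefficients are complex valued and the matrices $a_k=\{a_k^{ij}\}$ are
symmetric. We denote by $m\in\{2,4\}$ the order of $P$, and $Q$ has order less
than $m$. Setting $A_k=a_k(0)$ and $p_k(\zeta)=A_k\zeta\cdot\zeta$, we assume that
\begin{equation}\label{ell}
\re\big(c_kp_k(\xi)\big)>0\quad\text{for some }c_k\in\C\text{ and every }\xi\in\Rn.
\end{equation}
For $n\ge3$ this is just ellipticity, \cite{Br}. We say that $P$ has the
\emph{strong unique continuation property} if every solution to $Pu=0$ which is
$O(|x|^j)$ for all $j$ vanishes near the origin.

When $m=2$ and $A_1$ is real, the property holds with Lipschitz leading
coefficients, see \cite{Ar}, \cite{AB}, \cite{H83}. It also holds whenever the
coefficients are analytic. On the other hand Alinhac \cite{Al} showed that,
for genuinely complex symbols and for products, a $C^\infty$ lower order term
can destroy it. Two questions arise.

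\medskip
a) How fast can a nontrivial solution vanish at the origin?

b) For which Gevrey classes $G^s$ of coefficients does the property hold?
\medskip

Lerner \cite{Le} found that the property is recovered for $s$ close to $1$. The
reason is that a flat Gevrey solution vanishes at an exponential rate, which a
Carleman estimate can exclude. Colombini, Grammatico and Tataru \cite{CGT}
treated second order operators in $\R^n$, with an index depending on the
opening of the sector $p_1(\R^n)$. Colombini and Koch \cite{CK} treated
products of real operators, and \cite{KNS} deals with planar systems. These
results give sufficient conditions. To our knowledge the threshold in b) has
remained unknown, even for $m=n=2$.

We answer both questions, apart from the endpoints. We define a number
$\beta_*\in[0,\infty)$, depending only on the $A_k$. A nontrivial solution can
vanish like $e^{-|x|^{-\beta}}$ if $\beta<\beta_*$, and cannot if
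$\beta>\beta_*$. The threshold in b) is $s_*=1+1/\beta_*$. If $m=2$ and
$p_1(\R^n)$ is a sector of opening $\vartheta$, we find
\begin{equation}\label{value}
\beta_*=\frac{2\vartheta}{\pi-\vartheta},\qquad
s_*=\frac{\pi+\vartheta}{2\vartheta},
\end{equation}
provided that $n=2$ or $\vartheta\le\pi/3$.

Our starting point is the method of Morassi, Rosset and Vessella \cite{MRV} for
the plate equation, which builds on \cite{CK}. They take the weight
$e^{-\sigma^{-\beta}}$, with $\sigma^2$ a positive quadratic form. For each real
second order operator they compute a number $\omega_0$, which measures the lack
of convexity of $\log\sigma$, and they prove a Carleman estimate for
$\beta>\omega_0$. Then they choose a single $\sigma$ that makes $\omega_0$ small
for both factors of a product. The same conflict is present in one complex
operator. In the plane, the symbol
$p_1=e^{i\vartheta/2}\xi_1^2+e^{-i\vartheta/2}\xi_2^2$ satisfies
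\[
|p_1|^2=\big(|\xi|^2+2\sin(\vartheta/2)\xi_1\xi_2\big)
\big(|\xi|^2-2\sin(\vartheta/2)\xi_1\xi_2\big),
\]
and a weight suits $p_1$ exactly when it suits these two real factors. By
\cite[Proposition 4.3]{MRV}, the best quadratic form gives the conditions
\begin{equation}\label{old}
\beta>\frac{2\sin(\vartheta/2)}{1-\sin(\vartheta/2)},\qquad
s<\frac{1+\sin(\vartheta/2)}{2\sin(\vartheta/2)}.
\end{equation}
As far as we know, nothing better was available. Formula \eqref{value} replaces
$\sin(\vartheta/2)$ by the smaller number $\vartheta/\pi$. For instance, when
$\vartheta=\pi/3$ the bound $s<3/2$ becomes $s<2$.

We carry out the same optimization over all homogeneous $\sigma$, smooth or
not. This leads to a fully nonlinear eigenvalue problem, whose eigenvalue
$\beta_*$ is analogous to the scaling exponent of \cite{ASS}. The main new step
is the proof that this optimization loses nothing: every obstruction to the
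existence of a weight can be turned into a counterexample with Gevrey
coefficients.

Several ingredients are classical. The local Carleman estimate and the local
phases go back to H\"ormander \cite[Chapter 8]{H63}, and the analytic
amplitudes are those of \cite{Sj}. Cutting off an exponential solution where
another one dominates it is the device of Pli\'s \cite{Pl} and Alinhac
\cite{Al}. Perron's method and the doubling of variables come from the theory
of viscosity solutions \cite{CIL}.

The paper is organized as follows. Section \ref{S2} contains the notation and
the definition of $\beta_*$, and Section \ref{S3} the main results. In Section
\ref{S4} we prove the Carleman estimates, and in Section \ref{S5} the
uniqueness theorem. The counterexamples are constructed in Section \ref{S6}.
In Section \ref{S7} we compute $\beta_*$.

\section{Notation}\label{S2}

The product $\zeta\cdot\eta=\sum\zeta_j\eta_j$ is bilinear on $\C^n$. The index
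$k$ runs from $1$ to $m/2$, and $P_0=\prod_kp_k(\partial)$. A function $g$
belongs to $G^s$ if, locally, $|\partial^\alpha g|\le C^{|\alpha|+1}\alpha!^s$
for all $\alpha$. The letters $C$, $c$ denote positive constants.

Let $\cC_k=\{\zeta\in\C^n\setminus\{0\}:p_k(\zeta)=0\}$. For $q\in\Rn$ and a
real symmetric matrix $X$ we set
\begin{equation}\label{H}
V(q)=\bigcup_k\Big\{\frac{A_k\zeta}{q\cdot A_k\zeta}:\ \zeta\in\cC_k,\ \re\zeta=q\Big\},
\qquad H(q,X)=\max_{v\in V(q)}Xv\cdot\bar v .
\end{equation}

\begin{lem}\label{L:V}
The sets $V(q)$ are well defined, compact and nonempty, and
$V(tq)=t^{-1}V(q)$ for real $t\neq0$. If $v\in V(q)$, then $\re v$ and $\im v$
are linearly independent. If $v'\in V(q')$ and $|q-q'|\le|q'|/2$, then
\begin{equation}\label{Lip}
|v'|\le\frac{C}{|q'|},\qquad \dist(v',V(q))\le C\frac{|q-q'|}{|q'|^2},
\end{equation}
where $C$ only depends on the $A_k$. In particular $H$ is continuous.
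\end{lem}

\begin{proof}
Let $\zeta=q+i\xi\in\cC_k$. We have
$2q\cdot A_k\zeta=A_k\zeta\cdot\bar\zeta=p_k(q)+p_k(\xi)$, and by \eqref{ell}
this number has modulus at least $c|\zeta|^2$. Hence $|\zeta|\le C|q|$, and
$v=A_k\zeta/(q\cdot A_k\zeta)$ is a smooth function on $\cC_k$, homogeneous of
degree $-1$. Since $q\cdot v=1$ and $\xi\cdot v=i$, the map $y\mapsto y\cdot v$
sends $\R^n$ onto $\C$. So $\re v$ and $\im v$ are independent.

The tangent space to $\cC_k$ at $\zeta$ is $\{\eta:\eta\cdot v=0\}$. It follows
that $\re:\cC_k\to\Rn$ is a submersion. It is proper, hence onto, and it
commutes with dilations. Therefore the segment from $q'$ to $q$ lifts, from any
point above $q'$, to a path of length at most $C|q-q'|$. This gives \eqref{Lip}.
\end{proof}

For a real $C^2$ function $f$ with $\nabla f\ne0$ we write
$H[f]=H(\nabla f,\nabla^2f)$. This operator commutes with translations and
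dilations. Since $q\cdot v=1$ on $V(q)$, for $g'>0$ we have
\begin{equation}\label{chain}
H[g(f)]=\frac{H[f]}{g'(f)}+\frac{g''(f)}{g'(f)^2},
\qquad\text{hence}\qquad
H[-e^{-\beta f}]=\frac{e^{\beta f}}{\beta}\big(H[f]-\beta\big)
\end{equation}
for $\beta>0$. If a complex function $\Phi$ satisfies $\nabla\Phi\in\cC_k$ in an
open set, then $\nabla^2\Phi\,A_k\nabla\Phi=0$, and therefore
\begin{equation}\label{eik}
H[\re\Phi]\ge0 .
\end{equation}

Let $\psi$ be upper semicontinuous, with values in $[-\infty,\infty)$. We say
that $H[\psi]\ge\beta$ \emph{in the viscosity sense} if $H[f](x)\ge\beta$
whenever $f\in C^2$, $\nabla f(x)\ne0$ and $\psi-f$ has a finite local maximum
at $x$. We call $\psi$ \emph{log-homogeneous} if it is defined in $\Rn$, is not
identically $-\infty$, and $\psi(\lambda x)=\psi(x)+\log\lambda$ for $\lambda>0$.

\begin{definition}[Critical exponent]\label{D:beta}
The number $\beta_*$ is the supremum of those $\beta$ for which some
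log-homogeneous $\psi$ satisfies $H[\psi]\ge\beta$ in the viscosity sense. We
set $s_*=1+1/\beta_*$, with $s_*=\infty$ if $\beta_*=0$.
\end{definition}

If $\sigma\in C^2(\Rn)$ is positive and homogeneous of degree one, then
\begin{equation}\label{minmax}
\min H[\log\sigma]\le\beta_*\le\max H[\log\sigma].
\end{equation}
The first inequality holds because $H$ is nondecreasing in $X$. The second holds
because $\psi-\log\sigma$ attains its maximum for every log-homogeneous $\psi$.
Thus $\beta_*<\infty$. The function $\log|\zeta\cdot x|$, $\zeta\in\cC_1$, and
\eqref{eik} show that $\beta_*\ge0$.

\begin{rem}
For one real operator and a quadratic form $\sigma^2$, the right hand side of
\eqref{minmax} is the number $\omega_0$ of \cite{MRV}.
\end{rem}

\section{The sharp Gevrey index}\label{S3}

Throughout, $P$ is given by \eqref{P} near the origin and satisfies
\eqref{ell}. Solutions belong to $H^m_{loc}$.

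\begin{theo}[Sharp rate of vanishing]\label{T:rate}
\
\begin{itemize}
\item[(i)] Let the coefficients of $Q$ be bounded. Let those of the $L_k$ be
Lipschitz if $m=2$, and of class $C^{1,1}$ if $m=4$. If $Pu=0$ and
$u=O(e^{-|x|^{-\beta}})$ for some $\beta>\beta_*$, then $u=0$ near the origin.
\item[(ii)] Let $0<\beta<\beta_*$ and $s>1+1/\beta$. There exist an operator $Q$
of order less than $m$, whose coefficients are in $G^s$ and flat at the origin,
and a smooth solution to $(P_0+Q)u=0$ near the origin, such that
$u=O(e^{-|x|^{-\beta}})$ and $u$ does not vanish identically in any open set.
\end{itemize}
\end{theo}

\begin{theo}[Sharp Gevrey index]\label{T:gev}
If the coefficients of the $L_k$ and of $Q$ are in $G^s$ with $1<s<s_*$, then
$P$ has the strong unique continuation property. For every $s>s_*$ there is an
operator $Q$ of order less than $m$, with coefficients in $G^s$, such that
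$P_0+Q$ does not have this property.
\end{theo}

\begin{proof}
The second statement follows from Theorem \ref{T:rate}(ii). For the first we
argue as in \cite{Le}. Solutions to an elliptic equation with $G^s$ coefficients
are in $G^s$, \cite[Chapter 8]{LM}. If $u$ is flat at the origin, Taylor's
formula gives $|u(x)|\le C^{j+1}j!^{s-1}|x|^j$ for every $j$. Minimizing in $j$,
we get $|u(x)|\le C\exp(-c|x|^{-1/(s-1)})$. Since $1/(s-1)>\beta_*$, Theorem
\ref{T:rate}(i) applies.
\end{proof}

\begin{theo}[Value of the critical exponent]\label{T:val}
Let $m=2$, let $\vartheta\in[0,\pi)$ be the opening of the sector $p_1(\R^n)$,
and let $\beta_0=2\vartheta/(\pi-\vartheta)$.
\begin{itemize}
\item[(i)] We have $\beta_*\ge\beta_0$. For $0<\beta<\beta_0$, Theorem
\ref{T:rate}(ii) holds with $Q$ of order zero.
\item[(ii)] If $n=2$, or if $\vartheta\le\pi/3$, then $\beta_*=\beta_0$.
\item[(iii)] For every $\vartheta\in(\pi/3,\pi)$ there is a symbol in $\R^3$
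with opening $\vartheta$ and $\beta_*>\beta_0$.
\end{itemize}
\end{theo}

\begin{rem}
We make no claim for $\beta=\beta_*$ or $s=s_*$. When $n\ge3$ and
$\vartheta>\pi/3$, the threshold is given by Definition \ref{D:beta}, but we
have no closed formula for it.
\end{rem}

\section{Carleman estimate for second order operators and their products}\label{S4}

The estimate below is H\"ormander's, \cite[Theorem 8.3.1]{H63}. We include a
proof because we need it uniformly with respect to the coefficients.

\begin{prop}\label{P:carl}
Let $f$ be a real quadratic polynomial with $\nabla f(x_0)\ne0$ and
$H[f](x_0)<0$. There exist positive $\rho,\varepsilon,\tau_0,C$ with the
following property. If $L=\sum a^{ij}\partial^2_{ij}$ and
$|a-A_k|+|\nabla a|\le\varepsilon$ in $B_\rho(x_0)$ for some $k$, then
\begin{equation}\label{carl}
\sum_{j=0}^2\tau^{3-2j}\int e^{-2\tau f}|\nabla^ju|^2\le C\int e^{-2\tau f}|Lu|^2
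\end{equation}
for every $u\in H^2_0(B_\rho(x_0))$ and $\tau\ge\tau_0$.
\end{prop}

\begin{proof}
We may assume that $u$ is smooth. Let $w=e^{-\tau f}u$ and
\[
Z_j=\partial_j+\tau\partial_jf,\qquad Z_j^*=-\partial_j+\tau\partial_jf,\qquad
\|w\|_{(2)}^2=\sum_{j=0}^2\tau^{4-2j}\|\nabla^jw\|^2 .
\]
Then $e^{-\tau f}Lu=L_\tau w$, where $L_\tau=\sum a^{ij}Z_iZ_j$. The $Z_j$
commute with each other, and $[Z_i^*,Z_j]=-2\tau\partial^2_{ij}f$.

In each term $\int a^{ij}\overline{a^{hl}}\,Z_iZ_jw\,\overline{Z_hZ_lw}$ of
$\|L_\tau w\|^2$ we integrate by parts four times. We move one factor at a time,
alternately from the first and from the second function, and after each step we
commute the moved factor to the innermost position. The main terms add up to
$\|\sum\overline{a^{ij}}Z_i^*Z_j^*w\|^2\ge0$. A term in which a derivative falls
on the coefficients contains at most three factors $Z$, $Z^*$, so it is
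$O(\varepsilon\tau^{-1}\|w\|^2_{(2)})$. Each of the four pairs formed by one of
$Z_i,Z_j$ and one of $Z_h,Z_l$ is commuted once. Rearranging the resulting terms
in the same way, we obtain
\[
\|L_\tau w\|^2\ge-8\tau\int\nabla^2f\,(aZw)\cdot\overline{aZw}
-C(\varepsilon+\tau^{-1})\tau^{-1}\|w\|_{(2)}^2 .
\]

Let $\tau\ge\mu\ge1$. We add the inequality
$\|L_\tau w\|^2\ge\mu\tau^{-1}\|L_\tau w\|^2$. On the right hand side we replace
$a$ by $A_k$ and $Z$ by $\nabla+\tau q$, where $q=\nabla f(x_0)$. With
$\zeta=\tau q+i\xi$, Plancherel's theorem gives
\begin{multline*}
2\tau\|L_\tau w\|^2\ge\int\Big(\mu|p_k(\zeta)|^2
-8\tau^2\nabla^2f\,A_k\zeta\cdot\overline{A_k\zeta}\Big)|\hat w(\xi)|^2d\xi\\
-C\mu(\varepsilon+\rho+\tau^{-1})\|w\|_{(2)}^2 .
\end{multline*}
On the half sphere $\tau^2+|\xi|^2=1$, $\tau\ge0$, the zeros of $p_k(\zeta)$
have $\tau>0$. At these zeros the expression in parentheses is positive, because
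$H[f](x_0)<0$. By compactness and homogeneity, for a fixed large $\mu$ it is at
least $c(\tau^2+|\xi|^2)^2$. Choosing $\varepsilon$, $\rho$ and $1/\tau_0$
small, we get $\|w\|^2_{(2)}\le C\tau\|L_\tau w\|^2$, which is \eqref{carl}.
\end{proof}

Since $V(q)$ contains the vectors of both factors, the same weight serves for
$L_1$ and $L_2$. So we can iterate, as in \cite{CK} and \cite{MRV}.

\begin{cor}\label{C:prod}
Let $f$ be as above. Let the $L_k$ have the regularity in Theorem
\ref{T:rate}(i), with $|a_k-A_k|+|\nabla a_k|\le\varepsilon$ in $B_\rho(x_0)$.
For $u\in H^m_0(B_\rho(x_0))$ and $\tau\ge\tau_0$ we have
\begin{equation}\label{prod}
\sum_{j<m}\|e^{-\tau f}\nabla^ju\|\le C\|e^{-\tau f}(P-Q)u\|.
\end{equation}
\end{cor}

\begin{proof}
Only the case $m=4$ needs a proof. All norms below carry the weight
$e^{-\tau f}$. We apply \eqref{carl} for $L_2$ to $L_1u$, and for $L_1$ to $u$
and to $\partial_ju$. This gives
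\begin{gather*}
\tau^3\|L_1u\|^2+\tau\|\nabla L_1u\|^2\le C\|L_2L_1u\|^2,\qquad
\sum_{j=0}^2\tau^{6-2j}\|\nabla^ju\|^2\le C\tau^3\|L_1u\|^2,\\
\|\nabla^3u\|^2\le C\tau\|\nabla L_1u\|^2+C\tau\|\nabla^2u\|^2 .
\end{gather*}
These inequalities imply \eqref{prod}.
\end{proof}

\section{Unique continuation above the critical exponent}\label{S5}

\begin{proof}[Proof of Theorem \ref{T:rate}(i)]
By the interior $L^p$ estimates \cite{ADN}, $u$ is continuous. We work in a ball
where $|u|\le1$. Suppose that $u$ does not vanish identically in any
neighborhood of the origin. Fix $\beta_*<\beta_2<\beta_1<\beta$.

\emph{Step 1. Blow-up.} Let $\ell(r)=-\log\max_{|x|=r}|u|$. Then
$r^{\beta_1}\ell(r)\to\infty$ as $r\to0$. For large $j$, this function attains a
finite minimum over $(0,1/j]$ at some point $r_j$. Let
$\tau_j=\ell(r_j)$, so that $\tau_j\to\infty$, and define
\[
u_j(x)=u(r_jx),\qquad
M(x)=\limsup_{j\to\infty,\ y\to x}\tau_j^{-1}\log|u_j(y)|,\qquad x\ne0 .
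\]
The function $M$ is upper semicontinuous and $M\le0$. By the choice of $r_j$,
$M\le-|x|^{-\beta_1}$ for $|x|<1$, and $M\ge-1$ at some point of the unit sphere.

The function $u_j$ solves an equation of the form \eqref{P}. On compact sets,
its matrices $a_k(r_jx)$ tend to $A_k$ in the Lipschitz norm, and the
coefficients of its lower order part $Q$ are $O(r_j)$. For every ball $B$, the
interior estimates give
\begin{equation}\label{int}
\|u_j\|_{H^m(B)}+\sup_B|u_j|\le C_B\|u_j\|_{L^2(2B)}\qquad\text{for large }j .
\end{equation}

\emph{Step 2. $H[M]\ge0$ in the viscosity sense.} Otherwise some $f$ touches $M$
from above at a point $x_0$, with $\nabla f(x_0)\ne0$ and $H[f](x_0)<0$. We
replace $f$ by its second order Taylor polynomial plus a small multiple of
$|x-x_0|^2$. Then we still have $H[f](x_0)<0$ and $M(x_0)=f(x_0)$, and
$M\le f-c|x-x_0|^2$ in a ball $B_\rho(x_0)$ in which Corollary \ref{C:prod}
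applies.

Let $\chi\in C_0^\infty(B_{3\rho/4}(x_0))$ be equal to $1$ in $B_{\rho/2}(x_0)$.
We cover the support of $\nabla\chi$ by small balls and use \eqref{int} and the
definition of $M$. We find $\delta>0$ such that, for large $j$, the derivatives
of $u_j$ of order less than $m$, multiplied by $e^{-\tau_jf}$, have $L^2$ norm at
most $e^{-\delta\tau_j}$ on that support. Now we apply \eqref{prod} to
$\chi u_j$ with $\tau=\tau_j$. The lower order terms are absorbed, because
$r_j\to0$. Hence
\[
\|e^{-\tau_jf}u_j\|_{L^2(B_{\rho/2}(x_0))}\le Ce^{-\delta\tau_j}.
\]
By \eqref{int} on a small ball centered at $x_0$, we obtain
$M(x_0)\le f(x_0)-\delta/2$. This is a contradiction.

\emph{Step 3. Conclusion.} Let $\psi_1=-\beta_2^{-1}\log(1-M)$. By
\eqref{chain}, $H[\psi_1]\ge\beta_2$ in the viscosity sense. Moreover
$\psi_1\le\min\{0,(\beta_1/\beta_2)\log|x|\}$, so $\psi_1(x)-\log|x|\to-\infty$
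both at the origin and at infinity. Therefore
\[
\psi(x)=\sup_{\lambda>0}\big(\psi_1(\lambda x)-\log\lambda\big)
\]
is upper semicontinuous and log-homogeneous, and the supremum is attained
whenever it is finite. A function touching $\psi$ from above also touches one of
the dilates of $\psi_1$. Hence $H[\psi]\ge\beta_2$ in the viscosity sense, which
contradicts $\beta_2>\beta_*$.
\end{proof}

\section{Counterexamples below the critical exponent}\label{S6}

In this section $0<\beta<\beta_*$ is fixed. We begin with the local solutions
from which $u$ will be built.

\begin{lem}\label{L:wkb}
Let $f$ be $C^2$ near $x_0$, with $\nabla f(x_0)\ne0$ and $H[f](x_0)>0$. There
exist an index $k$, a complex neighborhood $U$ of $x_0$ and functions
$\Phi^\mu(x)$, holomorphic for $x\in U$ and $\mu$ near $0\in\C^n$, such that:
\begin{itemize}
\item[(a)] $\re\Phi^0(x_0)=f(x_0)$, and $\re\Phi^0\le f-c|x-x_0|^2$ for real $x$
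near $x_0$;
\item[(b)] $\nabla\Phi^\mu\in\cC_k$, and for each $x\in U$ the map
$\mu\mapsto(\Phi^\mu(x),\nabla\Phi^\mu(x))$ is a submersion into $\C\times\cC_k$;
\item[(c)] for each $\mu$ there are holomorphic functions $b_\tau$ on $U$,
converging uniformly as $\tau\to\infty$ to a function without zeros, such that
$|e^{-\tau\Phi^\mu}P_0(b_\tau e^{\tau\Phi^\mu})|\le Ce^{-c\tau}$ in $U$.
\end{itemize}
\end{lem}

\begin{proof}
We may take $x_0=0$. Let $q=\nabla f(0)$ and $X=\nabla^2f(0)$. Choose
$v\in V(q)$ with $Xv\cdot\bar v>0$, coming from $\zeta\in\cC_k$. In real linear
coordinates in which $v=e_1+ie_2$, write $z=x_1+ix_2$ and
$x''=(x_3,\dots,x_n)$. Then
\[
Xx\cdot x=\tfrac12(Xv\cdot\bar v)|z|^2+\re S_0(z,x''),
\]
where $S_0$ is a complex quadratic form in $z$ and $x''$. The symmetric matrix
$S$ of the form $S_0-x''\cdot x''$ satisfies $Sv=0$ and $\re S<X$.

The hyperplane $\Sigma=\{q\cdot x=0\}$ is noncharacteristic for
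$p_k(\nabla\Phi)=0$ near $\zeta$, because $q\cdot v\ne0$. By the
Cauchy--Kovalevskaya theorem we solve this equation, with gradient close to
$\zeta$ and with
\[
\Phi^\mu=f(0)+\zeta\cdot x+\tfrac12Sx\cdot x+\ell_\mu\quad\text{on }\Sigma .
\]
Here $\ell_\mu$ ranges over the small complex affine functions on $\Sigma$, and
$\ell_0=0$. The matrices $\nabla^2\Phi^0(0)$ and $S$ agree as forms on $\Sigma$,
and both annihilate $v$. So they are equal, and (a) follows. Near $\zeta$, the
set $\cC_k$ is a graph over the components tangent to $\Sigma$. Hence (b) holds
at $x=0$, and therefore nearby.

For $\Phi=\Phi^\mu$ we have
$e^{-\tau\Phi}p_k(\partial)e^{\tau\Phi}=\tau T+p_k(\partial)$, where
$T=2A_k\nabla\Phi\cdot\nabla+p_k(\partial)\Phi$. We straighten the vector field,
and we conjugate by a solution $b$ to $Tb=0$ without zeros. The operator becomes
$\tau\partial_{z_1}+R$, where $R$ has order two and bounded holomorphic
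coefficients in $\{d(z):=\rho-\sum|z_j|>0\}$. The number $\rho\le1$ can be taken
independent of $\mu$. Define
\[
g_0=1,\qquad \partial_{z_1}g_j=-Rg_{j-1},\qquad g_j|_{z_1=0}=0 .
\]
If $|g|\le d^{-(j-1)}$, Cauchy's inequalities give $|Rg|\le Cj^2d^{-j-1}$.
Integration in $z_1$ turns $d^{-j-1}$ into at most $d^{-j}/j$. By induction,
$|g_j|\le(Cj/d)^j$.

Let $b_\tau=b\sum_{j\le J}\tau^{-j}g_j$, where $J$ is the integer part of
$c\tau$ and $c$ is small. In $\{d>\rho/2\}$ we have $b_\tau=b(1+O(1/\tau))$, and
the remainder $\tau^{-J}Rg_J$ is exponentially small. If $m=4$, applying the
other factor of $P_0$ only costs a power of $\tau$. Shrinking $U$, we get (c).
\end{proof}

A \emph{patch} is a pair $(B,\Phi)$ with the following properties. The set $B$
is an open ball with center $x_0$ and radius less than $|x_0|/4$. The function
$\Phi=\Phi^0$ belongs to a family satisfying (b) and (c) in a complex
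neighborhood of $\overline B$, and $\re\Phi<-|x|^{-\beta}$ on $\overline B$. The
\emph{dilates} of the patch are $(2^{-j}B,\,2^{j\beta}\Phi(2^j\cdot))$,
$j\in\Z$. Their closed balls are pairwise disjoint.

A \emph{system} consists of finitely many patches, its generators, together with
all their dilates. It is \emph{complete} if its balls cover $\Rn$ and if, for
each patch $(B,\Phi)$ and each $x\in\partial B$, there is a patch $(B',\Phi')$
with $x\in B'$ and $\re\Phi'(x)>\re\Phi(x)$.

\begin{prop}\label{P:sys}
There exists a complete system.
\end{prop}

\begin{proof}
Choose $\beta'\in(\beta,\beta_*)$ and a log-homogeneous $\psi$ with
$H[\psi]\ge\beta'$ in the viscosity sense. Subtracting a constant, we may assume
that $\psi\le\log|x|-1$.

\emph{Step 1. The set $\{\psi>-\infty\}$ is dense.} Let $F$ be its closure in
$\Rn$, and suppose that $F\ne\Rn$. By connectedness there is $z\notin F$ with
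$d=\dist(z,F)<|z|/3$. Let $f=-t|x-z|^{-l}$, $t>0$. By \eqref{chain}, $H[f]<0$
for a fixed large $l$. There is a point of $B_{3d/2}(z)$ at which $\psi$ is
finite. Hence, for large $t$, the maximum of $\psi-f$ over
$F\cap\overline{B_{2d}(z)}$ is attained in the open ball. This is a finite local
maximum, a contradiction.

\emph{Step 2. Regularization.} For $\varepsilon>0$ let
\[
\kappa(x,y)=\frac{|x-y|^2}{2\varepsilon|x|^2},\qquad
\psi_\varepsilon(x)=\sup_{y\ne0}\big(\psi(y)-\kappa(x,y)\big).
\]
Given $\eta>0$, Step 1 provides a finite $\eta$-dense subset of the unit sphere
on which $\psi\ge-C_\eta$. By homogeneity,
\begin{equation}\label{low}
\psi_\varepsilon(x)\ge\log|x|-C_\eta-\eta^2/(2\varepsilon).
\end{equation}
If $y$ is a maximizer and $d=|x-y|/|x|$, it follows that
$d^2\le\eta^2+2\varepsilon(C_\eta+\log(1+d))$. Thus $d\to0$ as
$\varepsilon\to0$, uniformly in $x$.

\emph{Step 3. Perron's method.} Fix $K>1$. For a system $\cB$ let
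\[
N_\cB(x)=\max\big(\{-K|x|^{-\beta}\}\cup
\{\re\Phi(x):(B,\Phi)\in\cB,\ x\in\overline B\}\big).
\]
Call $\cB$ \emph{closed} if $\re\Phi<N_\cB$ on $\partial B$ for each of its
patches. In that case $N_\cB$ is continuous. The empty system is closed, and so
is the union of two closed systems. Let $E$ be the supremum of $N_\cB$ over all
closed systems. Then $E$ is lower semicontinuous, $E(2x)=2^{-\beta}E(x)$, and
$-K|x|^{-\beta}\le E\le-|x|^{-\beta}$. By compactness:
\begin{equation}\label{dini}
\parbox{0.8\textwidth}{a continuous function which is less than $E$ on a compact
set is less than $N_\cB$ on that set, for some closed $\cB$.}
\end{equation}

Suppose that $f\in C^2$ touches $E$ from below at $x_0$, with
$\nabla f(x_0)\ne0$ and $E(x_0)<-|x_0|^{-\beta}$. We claim that $H[f](x_0)\le0$.
Otherwise let $\Phi^0$ be given by Lemma \ref{L:wkb}. For a small ball $B$
centered at $x_0$ and a small $\delta>0$, the pair $(B,\Phi^0+\delta)$ is a
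patch, and $\re\Phi^0+\delta<E$ on $\partial B$. By \eqref{dini}, we can add this
patch and its dilates to a suitable closed system, and obtain a closed system.
Then $E(x_0)\ge E(x_0)+\delta$, which is absurd.

Let $e=-\beta^{-1}\log(-E)$. By the claim and \eqref{chain}, $H[f]\le\beta$
whenever $f$ touches $e$ from below, with nonzero gradient, at a point where
$e<\log|x|$.

\emph{Step 4. If $\varepsilon$ is small, independently of $K$, then
$e\ge\psi_\varepsilon$.} Suppose not. The function $\psi(y)-e(x)-\kappa(x,y)$ is
upper semicontinuous and invariant under $(x,y)\mapsto(2x,2y)$. So it attains a
positive maximum at a point $(x,y)$ with $1\le|x|\le2$. By Step 2, $d=|x-y|$ is
small. In particular $e(x)<\psi(y)\le\log|y|-1<\log|x|$. Set
\[
q'=\nabla_y\kappa=\frac{y-x}{\varepsilon|x|^2},\qquad
q=-\nabla_x\kappa=q'+\frac{d^2x}{\varepsilon|x|^4}.
\]
Varying $y$ along its ray, we find $y\cdot q'=1$. Hence $d>0$,
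$|q'|\ge d/(4\varepsilon)$ and $|q-q'|\le d|q'|$.

We use the theorem on sums \cite[Theorem 3.2]{CIL}, after truncating $\psi$ far
below $\psi(y)$. For each $\eta>0$ it gives symmetric matrices $X,Y$ such that
$(q',Y)$ is a limit of second order superjets of $\psi$ at points tending to
$y$, $(q,X)$ is a limit of subjets of $e$ at points tending to $x$, the values
of the functions at those points converge to $\psi(y)$ and $e(x)$, and
\begin{equation}\label{sums}
\begin{pmatrix}-X&0\\0&Y\end{pmatrix}\le\nabla^2\kappa+\eta(\nabla^2\kappa)^2 .
\end{equation}
Since $H$ is continuous, $H(q',Y)\ge\beta'$ and $H(q,X)\le\beta$. Choose
$v'\in V(q')$ with $Yv'\cdot\bar v'\ge\beta'$. By \eqref{Lip} there is
$v\in V(q)$ with $|v-v'|\le C\varepsilon$, and $|v|+|v'|\le C\varepsilon/d$.
Differentiating $\kappa$, we obtain
\[
\nabla^2\kappa\,(v,v')\cdot\overline{(v,v')}\le
\frac C\varepsilon\big(|v-v'|+d|v|\big)^2\le C\varepsilon .
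\]
We apply \eqref{sums} to the vector $(v,v')$ and let $\eta\to0$. This gives
$\beta'-\beta\le C\varepsilon$, where $C$ only depends on the $A_k$. For small
$\varepsilon$ this is false.

\emph{Step 5. Conclusion.} Fix such an $\varepsilon$. By \eqref{low} we can
choose $K$ so that $\psi_\varepsilon>\log|x|-\beta^{-1}\log K$. Then
$E>-K|x|^{-\beta}$. By \eqref{dini} and dilation invariance, there is a closed
system with $N_\cB>-K|x|^{-\beta}$ in $\Rn$. This system is complete.
\end{proof}

Let $\nu=1$ if $n\ge3$, and $\nu=2$ if $n=2$. We say that some patches
\emph{tie} at $x$ if their closed balls contain $x$ and their phases have the
same real part at $x$.

\begin{lem}\label{L:gen}
There is a complete system such that, whenever distinct patches
$\Phi_1,\dots,\Phi_l$ tie at $x$, the $l$ vectors
$\big((\nabla\Phi_i(x))^\alpha\big)_{|\alpha|\le\nu}$ are linearly independent.
\end{lem}

\begin{proof}
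We replace each generator $\Phi$ of a complete system by $\Phi^\mu$, with an
independent small parameter for each generator. By compactness, the system
remains complete. Patches whose closed balls have a common point come from
different generators. By (b), the map which sends $x$ and the parameters to
\[
(t_i,\zeta_i)_{i\le l}=(\re\Phi_i(x),\nabla\Phi_i(x))_{i\le l}
\in\prod_{i\le l}(\R\times\cC_{k_i})
\]
is a submersion. Consider a semialgebraic subset of the target of real
codimension greater than $n$. Its preimage has smaller dimension than the
parameter space. So, for almost all parameters, this subset is not reached at
any $x$. There are only countably many sets of patches to consider.

Let $n\ge3$. For $2\le l\le n+2$ consider the set where $t_1=\dots=t_l$ and
$\zeta_l$ lies in the complex affine span of $\zeta_1,\dots,\zeta_{l-1}$. This
span has dimension at most $l-2$, whereas $\cC_{k_l}$ has dimension $n-1$.
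\begin{itemize}
\item If $l\le n$, the real codimension is at least $(l-1)+2(n+1-l)\ge n+1$.
\item If $l=n+1$, it is at least $n+2$. Indeed $p_k$ cannot vanish on a complex
affine hyperplane, because the direction of such a hyperplane contains a nonzero
real vector.
\item If $l=n+2$, it is at least $l-1=n+1$.
\end{itemize}
Every minimal affinely dependent family has at most $n+2$ elements. Hence, for
almost all parameters, the gradients of tying patches are affinely independent.
This is the assertion.

Let $n=2$. The sets $\{t_1=t_2,\ \zeta_1=\zeta_2\}$ and $\{t_1=t_2=t_3=t_4\}$
have codimension at least three. So at most three patches tie, and their
gradients are distinct. Quadratic polynomials take arbitrary values at three
distinct points, and the assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:rate}(ii)]
We construct $Q$ of order at most $\nu$. This proves the statement unless
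$m=n=2$. That case is covered by Theorem \ref{T:val}(i) and (ii).

Take the system of Lemma \ref{L:gen}, with generators $(B_i,\Phi_i)$. Let $N(x)$
be the largest value of $\re\Phi(x)$ among the patches with $x\in\overline B$.
By completeness, $N$ is continuous and
$\{x\in\overline{B_i}:\re\Phi_i=N\}$ is a compact subset of $B_i$. Let
$s_0=s-1/\beta>1$. Choose $\chi_i\in G^{s_0}$, compactly supported in $B_i$ and
equal to $1$ near that subset. With $\tau_j=2^{j\beta}$ and $j_0$ large, set
\[
u(x)=\sum_i\sum_{j\ge j_0}\big(\chi_i\,b_{i,\tau_j}\,e^{\tau_j\Phi_i}\big)(2^jx),
\qquad u(0)=0 .
\]
Since $\re\Phi_i<-|x|^{-\beta}$, the function $u$ is smooth, flat at the origin,
and $O(e^{-|x|^{-\beta}})$.

Let $j$ be large, $y=2^jx$ and $\tau=\tau_j$. Near the annulus $1\le|y|\le2$ we
have $u=\sum_l\chi_lu_l$, with $u_l=b_{l,\tau}e^{\tau\Phi_l}$. Here $l$ runs over
a fixed finite set of patches, and the $b_{l,\tau}$ are as in (c). Fix a point
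$y_*$ of the annulus. Let $I$ be the set of patches which attain $N(y_*)$, and
label one of them by $1$. For $l\in I$ we have $\chi_l=1$ near $y_*$. Every other
patch either has $\chi_l=0$ near $y_*$, or satisfies
$\re\Phi_l(y_*)<\re\Phi_1(y_*)$.

As $\tau\to\infty$, the function $\tau^{-|\alpha|}e^{-\tau\Phi_l}\partial^\alpha u_l$
converges uniformly, in a complex neighborhood of $y_*$, to $(\nabla\Phi_l)^\alpha$
times a function without zeros. By Lemma \ref{L:gen} and Cramer's rule, there is
an operator $R=\sum_{|\alpha|\le\nu}c_\alpha\tau^{-|\alpha|}\partial_y^\alpha$
such that
\[
Ru_1=e^{\tau\Phi_1},\qquad Ru_l=0\quad\text{for }l\in I\setminus\{1\}.
\]
The $c_\alpha$ are holomorphic and uniformly bounded in a fixed complex
neighborhood of $y_*$. We shrink this neighborhood so that
$\re(\Phi_l-\Phi_1)$ is less than a negative constant for the relevant
$l\notin I$. We also require that, for $l\in I$, it be less than half of the
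exponent $c$ in (c). Then
\[
e^{-\tau\Phi_1}Ru=1+h,\qquad e^{-\tau\Phi_1}P_0u=g .
\]
Here $g$ and $h$ are finite sums of products of a derivative of some $\chi_l$
and a holomorphic function which is $O(e^{-c\tau})$ in that neighborhood.

On a small closed real ball $D$ around $y_*$, and for a small $\lambda>0$,
consider the Banach algebra norm
$\sum_\alpha\lambda^{|\alpha|}\alpha!^{-s_0}\sup_D|\partial^\alpha\cdot|$. In
this norm $g$ and $h$ are $O(e^{-c\tau})$, and so is $g/(1+h)$. Therefore
\begin{equation}\label{div}
P_0u=\frac{g}{1+h}\,Ru\quad\text{and}\quad Ru\ne0\qquad\text{in }D .
\end{equation}
In particular, near the origin $u$ does not vanish identically in any open set.

Finitely many of these balls cover the annulus. We return to the variable $x$
and combine the equations \eqref{div} by a partition of unity of class
$G^{s_0}$, invariant under dyadic dilations. We obtain $(P_0+Q)u=0$ in a
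punctured ball. Each coefficient $a$ of $Q$ satisfies
\[
|\partial^\alpha a(x)|\le C^{|\alpha|+1}\alpha!^{s_0}|x|^{-|\alpha|}e^{-c|x|^{-\beta}} .
\]
Since $t^{-j}e^{-ct^{-\beta}}\le C^{j}j!^{1/\beta}$, the function $a$ extends to
a function of class $G^{s_0+1/\beta}=G^s$ which is flat at the origin.
\end{proof}

\section{The critical exponent of a second order operator}\label{S7}

In this section we prove Theorem \ref{T:val}. The number $\beta_*$ does not
change under real linear changes of variables, or when $p_1$ is multiplied by a
constant. Diagonalizing two real quadratic forms, we may assume that
\[
A=A_1=\diag(e^{i\varphi_1},\dots,e^{i\varphi_n}),\qquad
|\varphi_j|\le\varphi:=\vartheta/2,\quad\varphi_1=\varphi,\quad\varphi_2=-\varphi .
\]
If $\vartheta=0$, then $H[\log|x|]=0$ and $\beta_*=0$. So let $\vartheta>0$, and
set $\gamma=\pi/2-\varphi$. Then
\begin{equation}\label{ang}
\beta_0\gamma/2=\varphi,\qquad(\beta_0+2)\gamma/2=\pi/2 .
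\end{equation}
For $a,b\ge0$, not both zero, and $0<\beta\le\beta_0$, define
\[
w=e^{i\gamma/2}a+e^{-i\gamma/2}b=\rho e^{it},\qquad
F(a,b)=\re w^{-\beta}=\rho^{-\beta}\cos\beta t .
\]
We have $|t|\le\gamma/2$, hence $F>0$. The vectors
$(\pm e^{i\gamma/2},\pm e^{-i\gamma/2},0,\dots,0)$ belong to $\cC_1$, and
\begin{equation}\label{kink}
\partial_bF(1,0)=\partial_aF(0,1)=-\beta\cos\big((\beta+2)\gamma/2\big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{T:val}(i)]
Let $\beta=\beta_0$. Then \eqref{kink} vanishes, so $M=-F(|x_1|,|x_2|)$ is $C^2$
where $(x_1,x_2)\ne0$. We set $M=-\infty$ elsewhere. By \eqref{eik} and
continuity, $H[M]\ge0$. By \eqref{chain}, $\psi=-\beta_0^{-1}\log(-M)$ satisfies
$H[\psi]\ge\beta_0$. Hence $\beta_*\ge\beta_0$.

Now let $\beta<\beta_0$ and $s>1+1/\beta$. We work in the plane of $x_1,x_2$. To
the quadrant with signs $\epsilon=(\epsilon_1,\epsilon_2)$ we associate
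\[
\Phi_\epsilon=-\Lambda\big(e^{i\gamma/2}\epsilon_1x_1+e^{-i\gamma/2}\epsilon_2x_2\big)^{-\beta}.
\]
We take $\Lambda$ so large that $\re\Phi_\epsilon<-(x_1^2+x_2^2)^{-\beta/2}$ in a
conic neighborhood of the closed quadrant. There $P_0e^{\Phi_\epsilon}=0$. The
number \eqref{kink} is now negative. So, in a thin sector on either side of a
coordinate half axis, the phase of the quadrant containing the point has a
strictly larger real part than the phase of the adjacent quadrant.

Let $\chi_\epsilon\in G^{s-1/\beta}$ be homogeneous of degree zero, equal to $1$
near the closed quadrant, and supported in the union of the quadrant and these
thin sectors. Set $u=\sum_\epsilon\chi_\epsilon e^{\Phi_\epsilon}$. Near the half
axes $P_0u=0$. At every other point a single phase dominates, so the argument
leading to \eqref{div} applies with $R=1$. It shows that $P_0u/u$, extended by
zero near the half axes, is in $G^s$ and flat at the origin. Regarding $u$ as a
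function on $\R^n$, we obtain the required example.
\end{proof}

From now on $\beta=\beta_0$. There are real diagonal matrices $D_a,D_b\ge0$ such
that
\[
A^{-1}=e^{-i\varphi}D_a^2+e^{i\varphi}D_b^2 .
\]
We define
\begin{equation}\label{weight}
a=|D_ax|,\qquad b=|D_bx|,\qquad \cF(x)=F(a,b).
\end{equation}
By \eqref{kink}, $\cF\in C^2(\Rn)$. It is positive and homogeneous of degree
$-\beta$.

\begin{lem}\label{L:id}
Let $a,b>0$ and $\rho=1$ at $x$. Let $\zeta\in\cC_1$ with
$\re\zeta=\nabla\cF(x)$, and let $v=A\zeta$. Put
\begin{gather*}
v_a=\nabla a\cdot v,\qquad v_b=\nabla b\cdot v,\\
\lambda_a=|D_av|^2-|v_a|^2\ge0,\qquad \lambda_b=|D_bv|^2-|v_b|^2\ge0 .
\end{gather*}
With $h=-\beta w^{-\beta-1}$, define $\eta,z\in\C$ by
\begin{align*}
y&:=e^{i\gamma/2}v_a+e^{-i\gamma/2}v_b=2\bar h\,\eta\cos\varphi,\\
y'&:=e^{-i\gamma/2}v_a+e^{i\gamma/2}v_b=2h(1+z)\cos\varphi .
\end{align*}
Then
\begin{equation}\label{id}
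\nabla^2\cF\,v\cdot\bar v=2\beta^3(\beta+1)\cos^2\!\varphi\;\mathcal D
+\beta\cos\varphi\,\big(\lambda_aG(\theta_a)+\lambda_bG(\theta_b)\big),
\end{equation}
where $\theta_a=\gamma/2+t$, $\theta_b=\gamma/2-t$,
\[
0\le\mathcal D\le2(|\eta|^2+|z|^2),\qquad
G(\theta)=\frac{1-\beta^2}{\sin\theta}\int_0^\theta\sin\beta r\,\sin r\,dr .
\]
\end{lem}

\begin{proof}
Write $\mathsf c=\cos\varphi=\sin\gamma$, $\mathsf s=\sin\varphi=\cos\gamma$ and
$Z=1+z$. We have $a=\sin\theta_a/\mathsf c$ and $b=\sin\theta_b/\mathsf c$. By
\eqref{ang}, $\partial_aF=-\beta\sin(\beta+1)\theta_a$ and
$\partial_bF=-\beta\sin(\beta+1)\theta_b$. Moreover
$\nabla^2a\,v\cdot\bar v=\lambda_a/a$, and similarly for $b$. The chain rule gives
\begin{multline}\label{hess}
\nabla^2\cF\,v\cdot\bar v=4\mathsf c^2\beta^3(\beta+1)\re(e^{i\beta t}\eta\bar Z)\\
-\beta\mathsf c\Big(\lambda_a\frac{\sin(\beta+1)\theta_a}{\sin\theta_a}
+\lambda_b\frac{\sin(\beta+1)\theta_b}{\sin\theta_b}\Big).
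\end{multline}
From $1-\mathsf se^{\mp i\gamma}=\mathsf ce^{\pm i\varphi}$ we get the two identities
\begin{align*}
2\mathsf c\,(e^{i\varphi}|v_a|^2+e^{-i\varphi}|v_b|^2)&=|y|^2+|y'|^2-2\mathsf s\,\bar yy',\\
2\mathsf c\,(e^{-i\varphi}av_a+e^{i\varphi}bv_b)&=wy'+\bar wy-2\mathsf s\,wy .
\end{align*}

We multiply the relation $2\nabla\cF=\zeta+\bar\zeta$ by $v$. Since
$\zeta\cdot v=0$, this yields
$hy+\bar hy'=e^{i\varphi}|D_av|^2+e^{-i\varphi}|D_bv|^2$. By the first identity,
\begin{multline}\label{c1}
S:=e^{i\varphi}\lambda_a+e^{-i\varphi}\lambda_b\\
=2\mathsf c\beta^2\big(\eta+Z-|\eta|^2-|Z|^2
+2\mathsf se^{-2i(\beta+1)t}\bar\eta Z\big).
\end{multline}
Multiplying the same relation by $x$ yields
$\re(hw)=\re(e^{-i\varphi}av_a+e^{i\varphi}bv_b)$. By the second identity,
\begin{equation}\label{c2}
\re\Big(e^{-i\beta t}z+\big(e^{i\beta t}-2\mathsf se^{i(\beta+2)t}\big)\eta\Big)=0 .
\end{equation}

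Define $\mathcal D$ by
\[
4\mathsf c^2\beta^3(\beta+1)\re(e^{i\beta t}\eta\bar Z)
-\beta(\beta+1)\mathsf c\re(e^{i\beta t}S)=2\mathsf c^2\beta^3(\beta+1)\mathcal D .
\]
We insert \eqref{c1} and expand in $\eta$ and $z$. The constant term vanishes,
and the linear terms form the left hand side of \eqref{c2}. What remains is
\[
\mathcal D=\cos\beta t\,(|\eta|^2+|z|^2)
+2\re\big(e^{i\beta t}(1-\mathsf se^{2it})\,\eta\bar z\big).
\]
Since $|2t|\le\gamma$ and $|\beta t|\le\varphi$, we have
\[
|1-\mathsf se^{2it}|^2=1+\mathsf s^2-2\mathsf s\cos2t\le1-\mathsf s^2\le\cos^2\beta t .
\]
This proves the bounds for $\mathcal D$.

Finally, $\re(e^{i\beta t}S)=\lambda_a\cos\beta\theta_a+\lambda_b\cos\beta\theta_b$.
So \eqref{hess} becomes \eqref{id}, with
$G(\theta)=(\beta+1)\cos\beta\theta-\sin(\beta+1)\theta/\sin\theta$.
Differentiating $G(\theta)\sin\theta$ gives the stated formula for $G$.
\end{proof}

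For $0<\theta\le\gamma$ we have $\beta\theta\le\vartheta<\pi$. Hence $G(\theta)$
has the sign of $1-\beta$. Notice that $\beta\le1$ if and only if
$\vartheta\le\pi/3$.

\begin{proof}[Proof of Theorem \ref{T:val}(ii)]
If $n=2$, then $\lambda_a=\lambda_b=0$. If $\vartheta\le\pi/3$, then $G\ge0$. In
both cases \eqref{id} is nonnegative. Since $V(-q)=-V(q)$, we obtain
$H[-\cF]\le0$ where $a,b>0$, and by continuity in all of $\Rn$. By
\eqref{chain}, the function $\sigma=\cF^{-1/\beta}$ satisfies
$H[\log\sigma]\le\beta$. Now \eqref{minmax} and (i) give $\beta_*=\beta_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:val}(iii)]
Let $A=\diag(e^{i\varphi},e^{-i\varphi},e^{i\varphi})$, so that
$a=(x_1^2+x_3^2)^{1/2}$ and $b=|x_2|$. By symmetry it is enough to consider
points with $x_3=0$, $x_1,x_2\ge0$ and $\rho=1$. Let
$\omega=(e^{i\gamma/2},e^{-i\gamma/2},0)$.

Suppose first that $a>0$. Identity \eqref{id} holds with $\lambda_b=0$, and it
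extends to $b=0$ with $v_b=v_2$. For $\zeta=h\omega$ we have $\eta=z=0$. By the
implicit function theorem, for small real $r$ there is
\[
\zeta=h\omega+i(\xi_1,\xi_2,r)\in\cC_1,\qquad\xi_1,\xi_2\text{ real and }O(r^2).
\]
For this vector, $\lambda_a=r^2$ and $\mathcal D=O(r^4)$. Since $G<0$,
expression \eqref{id} is negative for small $r\ne0$. Thus $H[-\cF]>0$ wherever
$a>0$.

To gain strictness on the axis $a=0$, let $M_\delta=-\cF+\delta a^2|x|^{-\beta-2}$,
$\delta>0$. At the points under consideration, $\nabla M_\delta$ is the real part
of a complex multiple of $\omega$. Hence $V(\nabla M_\delta)$ contains a multiple
of $v^0=A\omega$. We have $\nabla^2\cF\,v^0\cdot\bar v^0=0$, whereas
$\nabla^2(a^2|x|^{-\beta-2})v^0\cdot\bar v^0>0$ on the axis, and so near it.
Therefore $H[M_\delta]>0$ in a conic neighborhood of the axis which does not
depend on $\delta$. For small $\delta$ the same inequality holds outside this
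neighborhood, by continuity, and $M_\delta<0$. By \eqref{chain} and
\eqref{minmax}, applied to $\sigma=(-M_\delta)^{-1/\beta}$, we conclude that
$\beta_*>\beta_0$.
\end{proof}

\end{document}
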